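\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumitem,url}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\mathfrak d}
\newcommand{\kb}{\overline k}
\newcommand{\Kb}{\overline K}
\newcommand{\Pc}[1]{\Pi^{\rm c}_{#1}}
\newcommand{\ii}{^{\rm i}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Num}{Num}
\newcommand{\subsec}[2]{\medskip\noindent #1) {\it #2}\par\nobreak\smallskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defrem}[thm]{Definition/Remark}
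\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}

\title[Function fields among all fields]{Characterization of function fields among all fields by their pro-$\ell$ abelian-by-central Galois groups\\[4pt]
{\scriptsize --- with applications to Bogomolov's program ---}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a function field of transcendence degree $>1$ over any field of characteristic $\neq\ell$ containing the $\ell$-power roots of unity, and let $\Pc K$ be its pro-$\ell$ abelian-by-central Galois group. Let $L$ be an \emph{arbitrary} field containing a primitive $\ell^{\rm th}$ root of unity. We show that every isomorphism $\Pc K\to\Pc L$ is induced, on abelianizations and up to an $\ell$-adic unit, by a place from $L$ to the perfect closure of $K$, whose valuation is $\ell$-henselian with $\ell$-divisible value group. This gives: (i)~A description of all such fields $L$ with $\Pc L\cong\Pc K$, provided $K$ has finite transcendence degree over its prime field; (ii)~The Bogomolov--Pop conjecture over base fields which are neither assumed to be algebraically closed, nor to correspond to each other.
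\end{abstract}

\maketitle

\section{Introduction}

We start with some notation. Fix a prime $\ell$. For a field $F$, let $F\ii$ be its perfect closure, $G_F(\ell)$ its maximal pro-$\ell$ Galois group, and
\[
\Pc F\to\Pi_F
\]
the maximal \defi{abelian-by-central}, respectively \defi{abelian}, quotients of $G_F(\ell)$. A field $K$ is called a \defi{higher dimensional function field} if it is finitely generated over some subfield $k$ with $\td(K|k)>1$. The field $k$ is not part of the data.

\smallskip\noindent
{\bf Hypothesis.} Throughout, $K$ is a higher dimensional function field with $\chr(K)\neq\ell$, which contains the group $\mu:=\mu_{\ell^\infty}$ of all $\ell$-power roots of unity.
\smallskip

The program of \textsc{Bogomolov} [Bo] asks to recover $K$ from $\Pc K$ when $k$ is algebraically closed. This was achieved over $\overline{\mathbb F}_p$ by \textsc{Bogomolov--Tschinkel} [BT1], [BT2] and \textsc{Pop} [P1]. For $\td(K|k)>2$, \textsc{Pop} [P3] reduced it to recognizing the divisorial inertia, and settled the case where $\td(K|k)$ is large compared with the Kronecker dimension of $k$. For all algebraically closed $k$, the resulting Bogomolov--Pop conjecture was recently proved in [O1], and its mod $\ell$ form in [O2].

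These results compare $K$ with a field $L$ which is \emph{already known to be a function field}, and they use the geometry of $L$. There is an older and stronger kind of statement, in which nothing is known about $L$. The model is the theorem of \textsc{Artin--Schreier}: a field with the absolute Galois group of $\mathbb R$ is real closed. Its $p$-adic analogue is due to \textsc{Neukirch}, \textsc{Pop}, \textsc{Efrat} [Ef] and \textsc{Koenigsmann} [Ko]. The aim of this note is to prove a statement of this kind for function fields, using only Bogomolov's group $\Pc K$.

To formulate it, call a valuation $w$ of a field $L$ \defi{$\ell$-neutral} if its residue field $Lw$ has characteristic $\neq\ell$, and both its value group $wL$ and its group of principal units $U^1_w$ are $\ell$-divisible. If $L$ contains a primitive $\ell^{\rm th}$ root of unity, such a $w$ is $\ell$-henselian with trivial pro-$\ell$ inertia, hence $G_L(\ell)=G_{Lw}(\ell)$; see [EP], Chapters~4 and~5. An example is the field of Puiseux series over $K$. So these valuations cannot be seen by $\Pc L$. A field embedding $\phi:Lw\to K\ii$ then gives rise to a homomorphism
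\[
\Phi_\phi:\Pi_K=\Pi_{K\ii}\to\Pi_{Lw}=\Pi_L .
\]
The main result says that all isomorphisms arise in this way.

\begin{thm}\label{main}
Let $L$ be any field containing a primitive $\ell^{\rm th}$ root of unity, and let $\Phi:\Pi_K\to\Pi_L$ be the abelianization of an isomorphism of profinite groups $\Pc K\to\Pc L$. Then:
\begin{itemize}[leftmargin=30pt]
\item[{\rm1)}] There exist an $\ell$-neutral valuation $w$ of $L$, a field embedding $\phi:Lw\to K\ii$, and $\epsilon\in\Zl^\times$, such that $\Phi=\epsilon\cdot\Phi_\phi$.
\item[{\rm2)}] The valuation $w$ is unique, and $\phi$ is unique up to Frobenius twists.
\end{itemize}
\end{thm}

For $\ell=2$, the only condition on $L$ is $\chr(L)\neq2$. Even after passing to perfect closures, $\phi$ need not be onto, see Remark~\ref{proper}. It is onto when $K$ has finite transcendence degree over its prime field, e.g., for function fields over $\overline\Q$, $\overline{\mathbb F}_p$, $\Q^{\rm ab}$ or $\Q(\mu)$. This gives the first application.

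\begin{thm}\label{appl1}
Suppose that $K$ has finite transcendence degree over its prime field. For a field $L$ containing a primitive $\ell^{\rm th}$ root of unity, the following are equivalent:
\begin{itemize}[leftmargin=30pt]
\item[{\rm i)}] $\Pc L\cong\Pc K$.
\item[{\rm ii)}] $G_L(\ell)\cong G_K(\ell)$.
\item[{\rm iii)}] $L$ has an $\ell$-neutral valuation $w$ with $(Lw)\ii\cong K\ii$.
\end{itemize}
\end{thm}

For the second application, let $\Isom^{\rm F}(L,K)$ consist of the isomorphisms $L\ii\to K\ii$ modulo Frobenius twists. Let $\Isom^{\rm c}(\Pi_K,\Pi_L)$ consist of the isomorphisms $\Pi_K\to\Pi_L$ which lift to isomorphisms $\Pc K\to\Pc L$, modulo $\Zl^\times$.

\begin{thm}\label{appl2}
Let $L$ be a further higher dimensional function field containing a primitive $\ell^{\rm th}$ root of unity. Then $\Isom^{\rm F}(L,K)\to\Isom^{\rm c}(\Pi_K,\Pi_L)$, $\phi\mapsto\Phi_\phi$, is bijective.
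\end{thm}

When both base fields are algebraically closed, Theorem~\ref{appl2} is the theorem of [O1]. We use neither that theorem nor any other reconstruction theorem. The main inputs are the local theory of alternating pairs, due to \textsc{Bogomolov--Tschinkel}, \textsc{Pop}, \textsc{Topaz} and others, in the form given in [To2], and the theorem on disjoint divisors of \textsc{Bogomolov--Pirutka--Silberstein} [BPS], which follows work of \textsc{Totaro} and \textsc{Pereira}.

Several ideas are borrowed. Limits of inertia elements are used as in [P2], and specialization to residue fields algebraic over $\mathbb F_p$ as in [P3]. The last computation in Subsection~E) is in the spirit of [BT3]. In [BT2] and [O2], supports of divisors are bounded by the Hurwitz formula on residual curves. That formula is not available in the residue fields of an arbitrary field $L$. We use instead the classical descent proof of Fermat's theorem for polynomials, together with the Hodge index theorem.

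The proof needs $\ell$-adic coefficients, and it needs $\Phi$ to be bijective. It gives neither a mod $\ell$ form of Theorem~\ref{main}, nor the section conjecture formulated in [BRT].

\section{Proof of Theorem~\ref{main}}

\subsec{A}{Plan of the proof}

One may view $K$ as the function field of a surface. By Kummer theory, each $f\in L^\times$ has an $\ell$-adic divisor on that surface, a priori with infinitely many components. We have to show that, up to a universal factor, this is the divisor of a function.

\begin{itemize}[leftmargin=52pt]
\item[Step 1.] Attach to each prime divisor of $K$ a valuation of $L$ of residue characteristic $\neq\ell$. This splits the divisor of $f$ into zeros and poles, and defines ``fibers'' $f=c$.
\item[-] See Subsection~B), Propositions~\ref{local} and~\ref{neutral}.
\item[Step 2.] Show that a Fermat equation forces $f$ to have degree zero on a rational curve.
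\item[-] See Subsection~C), Proposition~\ref{fermat}.
\item[Step 3.] Apply this to exceptional curves, and deduce that the fibers of $f$ lie in an algebraic pencil.
\item[-] See Subsection~D), Proposition~\ref{pencil}.
\item[Step 4.] Compare the pencils of different elements, and obtain the field embedding $\phi$.
\item[-] See Subsection~E), Propositions~\ref{coordinate} and~\ref{embedding}.
\end{itemize}

\subsec{B}{Recovering valuations}

The letter $n$ always denotes a power of $\ell$. For valuations, $u\leq v$ means that $u$ is a coarsening of $v$. A valuation is called \defi{tame} if its residue characteristic is $\neq\ell$.

We enlarge $k$ inside $K$ until $\td(K|k)=2$ and $k$ is relatively algebraically closed. Purely inseparable extensions do not change Galois groups, so we may also suppose that $k$ is perfect. Then $K=k(X_0)$ for a smooth, projective, geometrically connected surface $X_0$, for which we fix a projective embedding. Since $\mu\subset k$, the field $k$ is infinite. A statement holds for a \defi{general section} if it holds for $C=X_0\cap H$, for all $k$-rational hyperplanes $H$ in some dense open set.

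\begin{fact}\label{bertini}
Let $a\in K^\times\setminus K^{\times\ell}$. A general section $C$ is smooth and geometrically connected, $a$ is a unit along $C$, and its residue is not in $k(C)^{\times\ell}$. For $a\in k^\times K^{\times\ell}$, the last claim holds because $k$ is algebraically closed in $k(C)$. Otherwise $K(\sqrt[\ell]a)|k$ is regular, and one applies Bertini's irreducibility theorem, [Jo], Th\'eor\`eme~6.3.
\end{fact}

\begin{lem}\label{roots}
The isomorphisms ${\rm H}^1(L,\Z/n)\to{\rm H}^1(K,\Z/n)$ induced by $\Phi$ preserve the relation $a\cup b=0$ in both directions. Further, $\mu\subset L$.
\end{lem}

\begin{proof}
One has $a\cup b=0$ iff $(a,b)$ lifts to a homomorphism into the Heisenberg group over $\Z/n$. Such a homomorphism factors through $\Pi^{\rm c}$, whence the first assertion.

Suppose that $\mu\cap L$ is finite, generated by $\zeta$ of order $\ell^m$. The characters of order $\ell$ of $\Pi_L\cong\Pi_K$ lift to characters of order $\ell^{m+1}$. So every cyclic extension $L'|L$ of degree $\ell$ lies in a cyclic one $L''|L$ of degree $\ell^{m+1}$, say with group $\langle\sigma\rangle$. Write $L''=L'(\beta)$ with $\sigma^\ell\beta=\zeta\beta$. Then $\sigma\beta/\beta\in L'$ has norm $\zeta$. Hence the non-zero class of $\zeta$ has trivial cup product with all of ${\rm H}^1(L,\Z/\ell)$. But $K$ has no such class: in Fact~\ref{bertini}, the cup product of $a$ with a uniformizer at $C$ has non-trivial residue.
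\end{proof}

For a field $F$ containing all $\ell$-power roots of unity, we set $\widehat F:=\varprojlim F^\times/n$ and view $\Pi_F$ as $\Hom(F^\times,\Zl)$. If $\chr(F)\neq\ell$, this is Kummer theory, after a choice of $\Zl(1)\cong\Zl$. Otherwise it is a definition. For a valuation $v$ of $F$ with unit group $U_v$, we set
\[
T_v:=\Hom(F^\times/U_v,\Zl)\ \subseteq\ Z_v:=\Hom(F^\times/U^1_v,\Zl).
\]
In each of the groups $F^\times$, $F^\times/U^1_v$, $vF$, the $\ell$-primary torsion is divisible. Hence an element is divisible by $n$ iff every homomorphism to $\Zl$ maps it into $n\Zl$.

Elements $\sigma,\tau\in\Pi_F$ \defi{alternate} if $\sigma(x)\tau(1-x)=\sigma(1-x)\tau(x)$ for all $x\neq0,1$. An element or a subset of $\Pi_F$ is \defi{valuative} if it lies in some $T_v$.

\begin{fact}[{[To2], Section 2}]\label{alt} The following hold:
\begin{itemize}[leftmargin=25pt]
\item[a)] If $\Sigma$ is valuative, there is a valuation $v_\Sigma$ such that $\Sigma\subseteq T_v$ iff $v_\Sigma\leq v$. In particular, $\Sigma$ kills no non-zero convex subgroup of $v_\Sigma F$.
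\item[b)] A set $\Sigma$ of pairwise alternating valuative elements is valuative. The elements which alternate with all of $\Sigma$ form the group $Z_{v_\Sigma}$.
\item[c)] If $\sigma,\tau$ alternate, then $a\sigma+b\tau$ is valuative for some $(a,b)\neq(0,0)$ in $\Zl^2$.
\item[d)] Two elements of $Z_v$ alternate iff their images in $Z_v/T_v=\Pi_{Fv}$ do.
\item[e)] If $v,v'$ are incomparable, with finest common coarsening $u$, then $U^1_vU^1_{v'}=U_u$. Hence $Z_v\cap Z_{v'}=T_u$.
\end{itemize}
In d), the map $Z_v\to\Pi_{Fv}$ is onto because $vF$ is torsion free, so that ${\rm Ext}(vF,\Zl)=0$.
\end{fact}

\begin{remarks}\label{rems} $\ $
\begin{itemize}[leftmargin=25pt]
\item[1)] Let $F$ be finitely generated and transcendental over some subfield. Then $F$ has two distinct discrete valuations of rank one. So $\Pi_F\neq0$, and by b) and e), no non-zero element alternates with all of $\Pi_F$.
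\item[2)] Let $(u_i)_i$ be valuations of $F$, and fix an ultrafilter on the index set. The elements which lie in $\cO_{u_i}$ for almost all $i$ form the ring of a valuation $\lim u_i$. It is tame if all $u_i$ are. If $\tau_i\in T_{u_i}$, then $\lim\tau_i\in T_{\lim u_i}$.
\item[3)] Let $\chr(F)\neq\ell$. By [MS], $\sigma,\tau$ alternate iff, for all $n$, one has $\sigma(a)\tau(b)\equiv\sigma(b)\tau(a)$ mod $n$ whenever $a\cup b=0$ in ${\rm H}^2(F,\Z/n)$. Hence $\Phi$ and $\Phi^{-1}$ preserve alternating pairs.
\end{itemize}
\end{remarks}

From now on we identify $\Pi:=\Pi_K=\Pi_L$ via $\Phi$, and dually $\widehat L=\widehat K$. We say that $a\in K^\times$ \defi{represents} $f\in L^\times$ mod $n$ if their classes in $K^\times/n=L^\times/n$ agree.

Let $g$ be a valuation of $K$, possibly trivial, such that $Kg$ is the function field of a surface over a perfect field of characteristic $\neq\ell$. The composition $v=v_C\circ g$ of $g$ with a prime divisor $v_C$ of $Kg$ is called a \defi{test valuation}. Its residue field $Kv$ is the function field of a curve, whose points $P$ give elements $\ord_P\in\Pi_{Kv}$.

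\begin{prop}\label{local}
Let $v$ be a test valuation. Then:
\begin{itemize}[leftmargin=25pt]
\item[{\rm1)}] $T_v$ is valuative for $L$. The coarsest valuation $w$ of $L$ with $T_v\subseteq T_w$ satisfies $T_w=T_v$ and $Z_w=Z_v$. In particular, $\Pi_{Lw}=\Pi_{Kv}$ and $\widehat{Lw}=\widehat{Kv}$.
\item[{\rm2)}] The valuation $w$ is tame.
\item[{\rm3)}] Each $\ord_P$ lifts to an element $\tau_P\in Z_v$ which lies in $T_{w_P}$ for some tame valuation $w_P\geq w$ of $L$. If $g$ is trivial, $\tau_P$ is a limit in $\Pi$ of prime divisors of $K|k$.
\end{itemize}
\end{prop}

\begin{proof}
To 1): Suppose that $\tau\in T_v$ is not valuative for $L$, and let $\sigma_1,\sigma_2\in Z_v$. By Fact~\ref{alt},~c), there are elements $\sigma_i'=a_i\sigma_i+b_i\tau$, with $a_i\neq0$, which are valuative for $L$. Let $w_i$ be their coarsest valuations. By b), $\tau\in Z_{w_1}\cap Z_{w_2}$, so by e), $w_1$ and $w_2$ are comparable. Thus $\sigma_1',\sigma_2'$ alternate, and so do $\sigma_1,\sigma_2$. This contradicts Remarks~\ref{rems},~1) for $Kv$. Hence $T_v$ is valuative for $L$, by b).

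The smallest non-zero convex subgroup of $vK$ is $\Z$, and $T_v$ does not kill it. So $v$ is the coarsest valuation of $K$ for the set $T_v$. By b), both $Z_v$ and $Z_w$ consist of the elements alternating with $T_v$. Finally, $T_w$ alternates with $Z_v$, so its image in $\Pi_{Kv}$ is zero.

To 2): Suppose that $w(\ell)>0$. By a), there is $\gamma\in wL$ with $0<\gamma\leq w(\ell)$ which is not killed by $T_w$. After dividing by a power of $\ell$, we may suppose that $\gamma\notin\ell\cdot wL$. Choose $\pi\in L$ of value $\gamma$. Let $\alpha^\ell=1+\pi$, and let $w'$ prolong $w$ to $L':=L(\alpha)$. One has $\prod_{\zeta^\ell=1}(\alpha-\zeta)=\pi$, and distinct $\zeta$ differ by elements of value $w(\ell)/(\ell-1)$. Since $\gamma\leq w(\ell)$, all the factors have value $\gamma/\ell$. So $L'|L$ is totally ramified of degree $\ell$, and $L'^\times=L^\times(\alpha-1)^\Z\, U^1_{w'}$. Hence the norms from $L'$ lie in $L^{\times\ell}\pi^\Z U^1_w$. Thus the classes $b\in L^\times/\ell$ with $(1+\pi)\cup b=0$ have cyclic image in $\Hom(Z_w,\Z/\ell)$.

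On the other hand, $Z_v=Z_w$ kills $1+\pi$, so $1+\pi$ is represented mod $\ell$ by some $a\in U^1_v$. Since $v$ is tame, the algebra $\cO_v[T]/(T^\ell-a)$ reduces to a product of $\ell$ copies of $Kv$. So every element of $Kv^\times$ is the residue of a norm from this algebra. Thus the classes $b$ with $a\cup b=0$ have infinite image in $\Hom(Z_v,\Z/\ell)$. This contradicts Lemma~\ref{roots}.

To 3): Choose a smooth model of $Kg$ on which $C$ is a smooth curve, and local parameters $z,s$ at $P$ with $C=\{z=0\}$. Let $v_n$ be the monomial prime divisor with $v_n(z)=n$ and $v_n(s)=1$. For $x\in Kg^\times$ and large $n$ one has
\[
v_n(x)=n\cdot v_C(x)+\ord_P\big(x/z^{v_C(x)}\big).
\]
So for $n=\ell^e\to\infty$, the $v_n$ converge in $\Pi_{Kg}$ to a lift of $\ord_P$. Lift $v_n$ to $\tau_n\in Z_g$, and let $\tau_P$ be the limit of the $\tau_n$ along a non-principal ultrafilter. Then $\tau_P\in Z_v$ lifts $\ord_P$. Each $\tau_n$ lies in $T_{v_n\circ g}$. By 1), 2) and Remarks~\ref{rems},~2), $\tau_P$ is valuative for $L$, and its coarsest valuation $w_P$ is tame. By b), $T_v\cup\{\tau_P\}$ is valuative for $L$, so $w$ and $w_P$ are comparable. As $\tau_P\notin T_w$, we get $w_P\geq w$.
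\end{proof}

Let $\Kb:=K\kb$. A prime divisor $D$ of $\Kb|\kb$, with normalized valuation $v_D$, restricts to a prime divisor of $K|k$ with the same value group. We write $\tau_D\in\Pi$ for the restriction of $v_D$, and $w_D$ for the valuation of $L$ given by Proposition~\ref{local}. Thus $T_{w_D}=\Zl\tau_D$. We write $Z_D:=Z_{w_D}$.

\begin{prop}\label{neutral}
The following hold:
\begin{itemize}[leftmargin=25pt]
\item[{\rm1)}] There is a finest valuation $w_0$ of $L$ with $Z_{w_0}=\Pi$. It is $\ell$-neutral, and it is a proper coarsening of every $w_D$.
\item[{\rm2)}] If $w_0$ is trivial, then each $f\in L^\times$ is a $w_C$-unit for a general section $C$.
\end{itemize}
\end{prop}

\begin{proof}
To 1): Neither $\Pi$ nor $Z_D$ consists of pairwise alternating elements. So by Fact~\ref{alt},~e), the valuations $u$ of $L$ with $Z_u=\Pi$ are comparable with each other and with every $w_D$. The intersection of their rings defines $w_0$. Since $T_{w_0}$ alternates with all of $\Pi$, it is zero. Hence $w_0L$ is $\ell$-divisible, and $w_0<w_D$. In particular, $w_0$ is tame. Every principal unit is killed by $\Pi$, so it is an $\ell^{\rm th}$ power, and one of its $\ell^{\rm th}$ roots is a principal unit.

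To 2): Otherwise the sections $C$ with $w_C(f)\neq0$ form a Zariski dense set. Choose an ultrafilter on this set which contains the traces of all dense open sets, and let $u:=\lim w_C$. Then $u(f)\neq0$, so $Z_u\neq\Pi$, and some $x\in U^1_u$ is non-zero in $\widehat K$. Write it as $\ell^j\cdot a$ with $a\notin\ell\widehat K$. For almost all $C$, the group $Z_C$ kills $x$, hence also $a$. This contradicts Fact~\ref{bertini}, applied to a representative of $a$ mod $\ell$.
\end{proof}

We replace $L$ by $Lw_0$, which has the same pro-$\ell$ Galois group. So we suppose from now on that $w_0$ is trivial.

\subsec{C}{Rational curves and Fermat descent}

\begin{defrem}\label{mult}
Set $A:=\mu\cup\{0,\infty\}$. Let $u$ be a tame valuation of a field $F\supset\mu$, and let $\tau\in T_u$ and $f\in F^\times$. For $c\in A$, $c\neq f$, define the \defi{multiplicity} $m_c=m_c(\tau,f)\in\Zl$ as follows. For $c\neq\infty$, set $m_c:=\tau(f-c)$ if $u(f-c)>0$. Set $m_\infty:=-\tau(f)$ if $u(f)<0$. In all other cases set $m_c:=0$. Since $u$ is tame, the elements of $A$ have distinct residues. Therefore:
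\begin{itemize}[leftmargin=25pt]
\item[a)] At most one $m_c$ is non-zero, and $\tau(f-c)=m_c-m_\infty$ for $c\neq\infty$.
\item[b)] Let $c_0,c_1,c_\infty\in A\setminus\{f\}$ be distinct. Let $f'$ be the image of $f$ under the M\"obius transformation which maps them to $0,1,\infty$. That transformation lies in ${\rm PGL}_2(\cO_u)$, hence $m_j(\tau,f')=m_{c_j}(\tau,f)$ for $j=0,1,\infty$.
\item[c)] Let $f\neq1$. If $\tau(f-1)=0$, then $m_0=\tau(f)$. Otherwise $m_0=0$. The same holds with equalities replaced by congruences mod $n$.
\end{itemize}
\end{defrem}

We set $N:=\ell^2$. All we need is that $N\geq3$.

\begin{prop}\label{fermat}
Let $E$ be a prime divisor of $\Kb|\kb$ which is a rational curve. Let $n\geq N$ and $f\in L\setminus\{0,1\}$. Suppose that $f$ and $f-1$ are represented mod $n$ by $v_E$-units $a,b\in K^\times$, whose residues $\bar a,\bar b$ have orders divisible by $N$ at all points $P$ of $E$. Then
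\[
d:=\sum_{P:\ n\,\mid\,\ord_P\bar b}\ord_P\bar a\ \equiv\ 0\pmod n.
\]
\end{prop}

\begin{proof}
We first specialize. Let $Y$ be a smooth projective model of $K|k$ such that $E\cong\PP^1$ is a curve on $Y_{\kb}$. Extend $Y$ to a smooth projective scheme with geometrically connected fibers over a finitely generated subring $R_0\subset k$ containing $1/\ell$. Over a suitable finitely generated $R_0$-algebra $R\subset\kb$, the curve $E$ extends to a relative curve $\PP^1_R$. After enlarging $R$, the functions $a,b$ are units at the generic points of all fibers of $\PP^1_R$, and their zeros and poles on $\PP^1_R$ are disjoint sections. Choose a valuation of $\kb$ whose ring contains $R$ and whose residue field is algebraic over a finite field.

The special fiber of $Y$ defines a valuation $g$ of $K$, and the special fiber of $E$ defines a prime divisor of $Kg$. Their composition is a test valuation $v$, at which $a,b$ are units. One has $Kv=\kappa(t)$, where $\kappa\supset\mu$ is algebraic over a finite field, because conics over such fields have rational points. The residues of $a,b$ in $\kappa(t)$ have the same pattern of zeros and poles as on $E$. So from now on $\bar a,\bar b$ denote these residues, and $P$ runs over $\PP^1(\overline\kappa)$. This does not change $d$.

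Let $w$ and $\tau_P$ be as in Proposition~\ref{local}. Then $\tau_P(f)\equiv\ord_P\bar a$ and $\tau_P(f-1)\equiv\ord_P\bar b$ mod $n$. If $w(f)>0$, then $\tau_P(f-1)=0$ for all $P$, so $d=\sum_P\ord_P\bar a=0$. If $w(f-1)>0$, then $\tau_P(f)=0$ for all $P$. If $w(f)<0$, then $\tau_P(f)=\tau_P(f-1)$ for all $P$. In these two cases each term of $d$ is divisible by $n$. So we may suppose that $f$ has a residue $\bar f\neq0,1$ in $M:=Lw$.

The group $\kappa^\times$ is $\ell$-divisible. Hence the maps $\ord_P$ identify $\widehat M=\widehat{\kappa(t)}$ with the completed group of divisors of degree zero on $\PP^1_\kappa$. In particular, an element of $M^\times$ all of whose orders are divisible by $N$ is an $N^{\rm th}$ power in $M$. Each $\ord_P$ lies in $T_u$ for the tame valuation $u=w_P/w$ of $M$. So for $x\in M^\times$ we can form the convergent sum
\[
\deg_M x:=\sum\nolimits_P m_c(\ord_P,x)\in\Zl .
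\]
By Definition/Remark~\ref{mult},~a), it does not depend on $c\in A\setminus\{x\}$. By c), $d\equiv\deg_M\bar f$ mod $n$.

Let $\mathcal F$ be the set of $x\in M\setminus\{0,1\}$ such that all orders of $x$ and of $x-1$ are divisible by $N$. It contains $\bar f$. Given $x\in\mathcal F$, write $x=y^N$. Taking $c=0$, we get $\deg_Mx=N\deg_My$. Since $x-1=\prod_{\zeta^N=1}(y-\zeta)$, each $m_\zeta(\ord_P,y)$ with $\zeta^N=1$ equals $0$ or $\ord_P(x-1)$. Thus it is divisible by $N$. Choose three distinct such $\zeta$, and let $x'$ be the corresponding M\"obius transform of $y$. By a) and b), $x'\in\mathcal F$ and $\deg_Mx'=\deg_My$. Hence $\deg_M(\mathcal F)\subseteq N\cdot\deg_M(\mathcal F)$, and $\deg_M$ vanishes on $\mathcal F$.
\end{proof}

\subsec{D}{Recovering pencils}

By a \defi{model} we now mean a smooth projective model of $\Kb|\kb$ dominating $\overline X_0:=X_0\otimes\kb$. Let $Y$ be a model, $f\in L^\times$, and $c\in A\setminus\{f\}$. The \defi{fiber of $f$ over $c$} is
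\[
\Delta_{c,Y}=\Delta_{c,Y}(f):=\sum\nolimits_{D\subset Y}m_c(\tau_D,f)\cdot D ,
\]
where $D$ runs over the curves on $Y$. Elements of $L^\times$ have representatives in $K^\times$, so this sum is finite mod $n$ for every $n$. For $c\neq\infty$, the difference $\Delta_{c,Y}-\Delta_{\infty,Y}$ is congruent mod $n$ to the divisor of a representative of $f-c$. Hence all fibers have the same class
\[
\delta_Y=\delta_Y(f)\in\Num(Y)\otimes\Zl ,
\]
where $\Num(Y)$ is the lattice of divisors modulo numerical equivalence. Fibers are compatible with push-forward. Let $\deg f\in\Zl$ be the intersection number of $\delta_{\overline X_0}$ with a hyperplane section. We call $f$ \defi{mobile} if $\deg f\neq0$. In that case $f\notin\mu$, and $1-f$ and all $\zeta f$, $\zeta\in\mu$, are mobile too.

Fix $f\in L^\times\setminus\mu$ and a subset $A_0\subset A$ with four elements. Call a model $Y$ \defi{$n$-adapted} if the supports of the divisors $\Delta_{c,Y}$ mod $n$, $c\in A_0$, are pairwise disjoint.

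\begin{lem}\label{adapted}
Every model is dominated by an $n$-adapted one. If $Y$ is $n$-adapted and $\beta:Y'\to Y$ is a morphism of models, then $\Delta_{c,Y'}\equiv\beta^*\Delta_{c,Y}$ mod $n$ for $c\in A_0$.
\end{lem}

\begin{proof}
For a prime divisor $D$, let $\mathbf m(D)\in(\Z/n)^{A_0}$ be the vector of the $m_c(\tau_D,f)$. It has at most one non-zero entry. The differences of its entries are the values mod $n$ of $v_D$ on fixed elements of $K^\times$. Let $E$ be the exceptional curve of the blow-up of a point $y$ of a model. It follows that $\mathbf m(E)$ differs from
\[
\mathbf m_y:=\sum\nolimits_D{\rm mult}_y(D)\cdot\mathbf m(D)
\]
by a vector $(s,s,s,s)$. If at most two of the four supports pass through $y$, then two entries of $\mathbf m_y$ vanish. So $s=0$ and $\mathbf m(E)=\mathbf m_y$. This proves the second assertion.

For the first one, resolve the divisors of those fixed elements of $K^\times$. Then the union of the four supports has simple normal crossings. At a point $y$ of two supports, $\mathbf m(E)=\mathbf m_y$ would have two non-zero entries. So there is no such point.
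\end{proof}

A \defi{pencil} is a morphism $\pi:X\to B$ from a model onto a smooth projective curve, such that $\kb(B)$ is algebraically closed in $\Kb$. We identify pencils having the same subfield $\kb(B)$. On a common model, the fibers of two distinct pencils have positive intersection number. So every fiber of one has a component which is horizontal for the other. Further, only finitely many curves are vertical for both.

\begin{prop}\label{pencil}
Let $f$ be mobile. There are a unique pencil $\pi_f:X\to B_f$, and non-zero formal sums $\dd_c$, $c\in A$, of points of $B_f$ with coefficients in $\Ql$, such that:
\begin{itemize}[leftmargin=25pt]
\item[{\rm1)}] On every model $Y$ dominating $X$, the fiber $\Delta_{c,Y}$ is the pull-back of $\dd_c$.
\item[{\rm2)}] The $\dd_c$ have pairwise disjoint supports, and they all have the same degree.
\end{itemize}
\end{prop}

\begin{proof}
Fix $A_0$, and let $X$ be an $N$-adapted model.

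\smallskip
{\bf Claim.} {\it For every morphism of models $\beta:Y\to X$ one has $\delta_Y=\beta^*\delta_X$.}
\smallskip

It suffices to prove this mod $n$, for $n\geq N$ and $n$-adapted $Y$. The lattice $\Num(Y)$ is the orthogonal sum of $\beta^*\Num(X)$ and the unimodular lattice spanned by the exceptional curves. So we must show that $\delta_Y\cdot E\equiv0$ mod $n$ for every exceptional curve $E$. If $E$ lies in one of the four supports mod $n$, then it is disjoint from the others, and we are done.

Suppose that it does not. The point $\beta(E)$ lies on at most one of the supports mod $N$ on $X$. Let $c_0,c_1,c_\infty\in A_0$ belong to three other supports, and let $f'$ be the corresponding M\"obius transform of $f$. We can represent $f'$ and $f'-1$ mod $n$ by $v_E$-units $a,b\in K^\times$, and
\[
{\rm div}(a)\equiv\Delta_{c_0,Y}-\Delta_{c_\infty,Y},\qquad
{\rm div}(b)\equiv\Delta_{c_1,Y}-\Delta_{c_\infty,Y}\pmod n.
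\]
By Lemma~\ref{adapted}, these divisors are divisible by $N$ near $E$. So Proposition~\ref{fermat} applies. The three fibers have disjoint supports mod $n$, so the sum $d$ there is congruent to $\Delta_{c_0,Y}\cdot E$. This proves the Claim.

It follows that $\Delta_{c,Y}=\beta^*\Delta_{c,X}$ for all $c\in A$, because the difference is exceptional and numerically trivial.

Let $\mathcal S$ be the set of curves occurring in some $\Delta_{c,X}$, $c\in A$. Since $\delta_X\neq0$, all fibers are non-zero. They have no common components, so $\mathcal S$ is infinite. Let $D\in\mathcal S$ occur in $\Delta_{c,X}$, with a coefficient which is non-zero mod $n$. Choose a model $Y\to X$ which is $n$-adapted for a set of four elements containing $c$. The strict transform $\widetilde D$ is then disjoint from the support mod $n$ of another fiber. By the Claim, $\delta_X\cdot D=\delta_Y\cdot\widetilde D\equiv0$ mod $n$. Letting $n$ grow, we get
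\[
\delta_X\cdot D=0\quad\hbox{for all }D\in\mathcal S.
\]

Let $W\subseteq\Num(X)\otimes\Q$ be the span of $\mathcal S$. Then $\delta_X$ is a non-zero element of the radical of the intersection form on $W\otimes\Ql$. So the form on $W$ is degenerate. By the Hodge index theorem, its radical is a line $\Q\eta$, and $W/\Q\eta$ is negative definite. Distinct curves have non-negative intersection, and a Euclidean space contains no infinite family of non-zero vectors with pairwise non-positive products. Hence all but finitely many $D\in\mathcal S$ have class in $\Q\eta$. These curves are pairwise disjoint.

By [BPS], infinitely many pairwise disjoint irreducible curves on a smooth projective surface over an algebraically closed field lie in the fibers of a morphism onto a curve. Let $\pi_f:X\to B_f$ be its Stein factorization. Our curves have square zero, so by Zariski's lemma the class of a fiber spans $\Q\eta$. Hence all of $\mathcal S$ is vertical, and $\delta_X$ is a multiple of the fiber class. So the part of $\Delta_{c,X}$ in a given fiber is orthogonal to all components of that fiber. By Zariski's lemma again, it is a $\Ql$-multiple of the fiber. This gives 1). Assertion 2) follows, and so does uniqueness, since $\Delta_{c,X}$ contains a whole fiber.
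\end{proof}

At this point the $\dd_c$ might still be infinite sums. To go further we need a supply of mobile elements. We use the approximation theorem of \textsc{Ribenboim} [Ri]: Let $u_1,\dots,u_r$ be pairwise incomparable valuations of $L$, and let $\gamma_i\in u_iL$. Suppose that any two $\gamma_i,\gamma_j$ agree in the value group of the finest common coarsening of $u_i,u_j$. Then some $x\in L^\times$ has $u_i(x)=\gamma_i$ for all $i$.

\begin{lem}\label{approx}
Let $f_1,\dots,f_r\in L^\times$, a finite set $\Sigma$ of prime divisors, and finitely many pencils be given. There is $g\in L^\times$, a $w_D$-unit for all $D\in\Sigma$, such that $g$ and all $f_ig$ are mobile, and their pencils have base $\PP^1$ and differ from the given ones.
\end{lem}

\begin{proof}
We may suppose that $f_1=1$. Let $e$ be the degree of $X_0$. Choose $j\geq1$ and then $n$ such that $\deg f_i+je\not\equiv0$ mod $n$ for all $i$. Add to $\Sigma$ the curves $D\subset\overline X_0$ with $\tau_D(f_i)\not\equiv0$ mod $n$ for some $i$. Let $C\neq C'$ be general sections. They contain no center of a member of $\Sigma$, and $C$ is horizontal for the given pencils. By Proposition~\ref{neutral},~2), all $f_i$ are units at $w_C$ and $w_{C'}$. Let $g_0\in L^\times$ be represented mod $n$ by a function with divisor $j(C-C')$.

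Consider the valuations $w_D$ for $D\in\Sigma\cup\{C,C'\}$, counting conjugate divisors once. The groups $\Zl\tau_D$ meet pairwise trivially. So these valuations are pairwise incomparable, and their common coarsenings have $\ell$-divisible value groups. Let $\Gamma_D\neq0$ be the convex subgroup of $w_DL$ which defines the finest coarsening shared by $w_D$ with another one. We choose
\[
\gamma_D\in\Gamma_D\cap\big(w_D(g_0)+n\cdot w_DL\big),
\]
with $\gamma_D=0$ for $D\in\Sigma$, and $\gamma_C>0>\gamma_{C'}$. For $D\in\Sigma$ this is possible because $\tau_D(g_0)\equiv0$ mod $n$. For $C$ and $C'$ it is possible because $w_DL/\Gamma_D$ is $\ell$-divisible. The elements $(\gamma_D-w_D(g_0))/n$ satisfy Ribenboim's condition, so they are the values of some $x\in L^\times$. Set $g:=g_0x^n$. On $\overline X_0$ we get
\[
\Delta_0(f_ig)\equiv\Delta_0(f_i)+jC\pmod n.
\]
Hence $f_ig$ is mobile, and $C$ is vertical for its pencil. So this pencil differs from the given ones. Since $C$ is ample, the pencil is not a morphism on $\overline X_0$. So its base is dominated by an exceptional curve, and is $\PP^1$.
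\end{proof}

\subsec{E}{Recovering the functions}

For a field $F\supseteq\kb$, set $\cP(F):=(F^\times/\kb^\times)\otimes\Ql$, and write $[t]$ for the class of $t\in F^\times$. Note that $\cP(F)=\cP(F\ii)$. For subfields of a common field one has $\cP(F)\cap\cP(F')=\cP(F\cap F')$.

\begin{lem}\label{psi}
There is a unique homomorphism $\psi:L^\times\to\cP(\Kb)$ with $v_D(\psi f)=\tau_D(f)$ for all prime divisors $D$. If $f$ is mobile and $c\in A\setminus\{\infty\}$, then $\psi(f-c)$ lies in $\cP(\kb(B_f))$, and its divisor on $B_f$ is $\dd_c-\dd_\infty$.
\end{lem}

\begin{proof}
Uniqueness is clear. Let $f$ be mobile. Choose $g$ such that $g$ and $fg$ are mobile, with pencils different from $\pi_f$. On a common model, a curve $D$ with $\tau_D(f)\neq0$ is vertical for $\pi_f$, and also for $\pi_g$ or $\pi_{fg}$. So there are only finitely many such $D$, and $\dd_0-\dd_\infty$ is a finite sum of degree zero. If $B_f=\PP^1$, it is the divisor of an element of $\cP(\kb(B_f))$, which we take as $\psi f$. By Lemma~\ref{approx}, every element of $L^\times$ is a quotient of two such $f$. This defines $\psi$.

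The functions with $\pi_f$-vertical divisor are exactly those in $\kb(B_f)$. Tensoring with $\Ql$ gives the last assertion.
\end{proof}

\begin{defrem}\label{core}
Let $f$ be mobile. Inside an algebraic closure of $\kb(B_f)$, consider perfect closures $F$ of one-variable function fields over $\kb$, such that $\cP(F)$ contains $\psi f$ and $\psi(f-1)$. Let $S_0(F)$, $S_1(F)$, $S_\infty(F)$ be the sets of places of $F|\kb$ at which only the first, only the second, respectively both of these elements have non-zero order. For $F=\kb(B_f)\ii$, these are the supports of $\dd_0,\dd_1,\dd_\infty$. For two such fields $F'\subseteq F$, the set $S_c(F)$ is the full preimage of $S_c(F')$. So these sets are finite and non-empty. The Hurwitz formula, applied over three places of $F'$, gives
\[
[F:F']\ \leq\ 2\,{\rm genus}(F)-2+|S_0(F)|+|S_1(F)|+|S_\infty(F)|. \leqno{(*)}
\]
Our family of fields is closed under finite intersections. By $(*)$, it has a smallest member $F^0_f$. In the same way there is a smallest member $F_f\supseteq F^0_f$ such that $\cP(F_f)$ contains $\psi(f-c)$ for all $c\in A\setminus\{\infty\}$. Both lie in $\kb(B_f)\ii$.
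\end{defrem}

\begin{lem}\label{transport}
For any mobile $f,f'$ there is a $\kb$-isomorphism $F_f\to F_{f'}$ which maps $\psi(f-c)$ to $\psi(f'-c)$ for all $c\in A\setminus\{\infty\}$.
\end{lem}

\begin{proof}
Choose $g$ such that $g$, $g/f$, $g/f'$ are mobile, with pencils different from $\pi_f$ and $\pi_{f'}$. By symmetry, it suffices to treat the pair $f,g$. Set $h:=g/f$. The divisor $\Delta_1(h)$ contains a whole fiber of $\pi_h$, hence a curve $D$ which is horizontal for $\pi_f$. Then $h\in U^1_{w_D}$.

For the points $P$ of the normalization of $D$, let $\tau_P$ and $w_P$ be as in Proposition~\ref{local},~3). Recall that $\tau_P$ is a limit of prime divisors. So if $x\in L^\times$ has $\tau_D(x)=0$, then $\tau_P(x)$ is the order at $P$ of the restriction $\psi x|_D\in\cP(\kb(D))$.

We claim that the residue of $f$ at $w_D$ does not lie in $A$. Suppose that it does, and let $c',c''\in\mu$ be distinct and different from that residue. Then $(f-c')/(f-c'')$ is a unit at each of the tame valuations $w_P\geq w_D$. So its image under $\psi$ has trivial divisor on $D$. But this divisor is the pull-back of $\dd_{c'}-\dd_{c''}\neq0$. This proves the claim.

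Hence $g-c=(f-c)+f(h-1)$ lies in $(f-c)U^1_{w_D}$, for all $c\neq\infty$. Therefore $\psi(f-c)$ and $\psi(g-c)$ have order zero along $D$, and they have the same non-zero restriction to $D$. In particular, $D$ is horizontal for $\pi_g$ as well. So $F_f$ and $F_g$ embed in $\kb(D)\ii$. By minimality, their images coincide.
\end{proof}

\begin{prop}\label{coordinate}
There is $\lambda\in\Ql^\times$ with the following property: For every mobile $f$ there is a unique $\phi(f)\in\kb(B_f)\ii\setminus\kb$ such that
\[
\psi f=\lambda\cdot[\phi(f)],\qquad\psi(1-f)=\lambda\cdot[1-\phi(f)].
\]
Moreover, $F^0_f=\kb(\phi(f))\ii$.
\end{prop}

\begin{proof}
For $\zeta\in\mu$ one has $\psi(\zeta f-c)=\psi(f-c/\zeta)$, so $F_{\zeta f}=F_f$. Lemma~\ref{transport} gives automorphisms $\rho_\zeta$ of $F_f|\kb$ which map $\psi(f-c)$ to $\psi(f-c/\zeta)$. They are pairwise distinct, and they fix $\psi f\neq0$. Expanding $\psi f$ in a $\Q$-basis of $\Ql$, we find $u\in F_f\setminus\kb$ with $\rho_\zeta(u)\in\kb^\times u$ for all $\zeta$. So the $\rho_\zeta$ preserve the separable closure of $\kb(u)$ in $F_f$, which is a function field with perfect closure $F_f$.

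Thus the smooth projective curve of this field has infinitely many automorphisms preserving the support $S_0\cup S_\infty$ of the divisor of $\psi f$. Therefore it is $\PP^1$, and $S_0$ and $S_\infty$ are single points. The same then holds for the subfield $F^0_f$. Since $F^0_{1-f}=F^0_f$, applying this to $1-f$ shows that $S_1(F^0_f)$ is a single point too.

Hence $F^0_f=\kb(t)\ii$, where $t$ takes the values $0,1,\infty$ at the three points. Then $\psi f=\lambda[t]$ and $\psi(1-f)=\lambda[1-t]$ for some $\lambda$. The two factors agree, because the two orders at $t=\infty$ agree. We fix $t$ and $\lambda$ for one mobile $f$, and carry them over to all others by Lemma~\ref{transport}. Finally, a non-constant $t$ is determined by $[t]$ and $[1-t]$.
\end{proof}

\begin{prop}\label{embedding}
The map $\phi$ extends to a field embedding $\phi:L\to K\ii$, and $\tau_D(f)=\lambda\cdot v_D(\phi(f))$ for all $f\in L^\times$ and all prime divisors $D$.
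\end{prop}

\begin{proof}
Mobile elements generate $L^\times$. So for every $f\in L^\times$ there is $t_f\in(\Kb\ii)^\times$, unique up to $\kb^\times$, with $\psi f=\lambda[t_f]$.

\smallskip
{\bf Claim 1.} {\it $f$ is mobile iff $t_f\notin\kb$.}
\smallskip

For mobile $f$, Definition/Remark~\ref{mult},~c) gives $m_0(\tau_D,f)=\lambda\max(0,v_D(t_f))$. Neither side changes when $f$ is multiplied by a $w_D$-unit. So by Lemma~\ref{approx}, the formula holds for all $f$. Thus $\Delta_0(f)$ is $\lambda$ times the divisor of zeros of $t_f$, which proves Claim~1.

\smallskip
{\bf Claim 2.} {\it Let $f,g$ be mobile, and suppose that $s:=\phi(f)$ and $t:=\phi(g)$ are algebraically independent over $\kb$. Then $\phi(f/g)=s/t$.}
\smallskip

By Claim~1, $f/g$ and $(1-f)/(1-g)$ are mobile. Their images under $\phi$ are $c\,s/t$ and $c'(1-s)/(1-t)$, for some $c,c'\in\kb^\times$. We compute $\psi(g-f)$ in two ways, using
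\[
g\Big(1-\frac fg\Big)=g-f=-(1-g)\Big(1-\frac{1-f}{1-g}\Big).
\]
This shows that $t-cs$ and $(1-t)-c'(1-s)$ are proportional over $\kb$. Hence $c'=1$ and $c=1$, which proves Claim~2.

Claim~2 applies whenever $\pi_f\neq\pi_g$. For $x\in L^\times$, choose $g$ such that $g$ and $xg$ are mobile, and consider $\phi(xg)/\phi(g)$. By Claim~2, another choice $g'$ gives the same value if $\pi_{g'}\neq\pi_g$ and $\pi_{xg'}\neq\pi_{xg}$. By Lemma~\ref{approx}, any two choices can be compared in this way with a third one. If $x$ is mobile, the value is $\phi(x)$, as one sees from Claim~2 by taking $\pi_g\neq\pi_x$. So we may denote it by $\phi(x)$ for all $x$. Choosing $g$ such that $g$, $yg$, $xyg$ are mobile, we get $\phi(xy)=\phi(x)\phi(y)$. Set $\phi(0):=0$.

For mobile $f$ one has $\phi(1-f)=1-\phi(f)$. So $\phi(x-y)=\phi(x)-\phi(y)$ whenever $x/y$ is mobile. Exchanging $x$ and $y$ gives $\phi(-1)=-1$. Hence $\phi(x+y)=\phi(x)+\phi(y)$ if $x/y$ is mobile, or if $x+y=0$. For all other $x,y\in L^\times$, choose $z$ such that $z/y$ and $z/(x+y)$ are mobile. By Claim~1, $(y+z)/x=(y/x)(1+z/y)$ is mobile too. Therefore
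\[
\phi(x+y)+\phi(z)=\phi(x+y+z)=\phi(x)+\phi(y)+\phi(z).
\]
So $\phi$ is a field embedding into $\Kb\ii$.

Conjugate prime divisors have the same $\tau_D$. So the image of $\psi$ is fixed by ${\rm Gal}(\kb|k)$. As $\phi(f)$ is determined by $\psi f$ and $\psi(1-f)$ for mobile $f$, it is fixed too. Hence $\phi(L)\subseteq K\ii$.
\end{proof}

\subsec{F}{End of the proof of Theorem~\ref{main}}

To 1): Let $p$ be the characteristic exponent of $K$. The map $\tau_D$ takes a unit value on $L^\times$, and $v_D\circ\phi$ takes values in $\Z[1/p]\subset\Zl$. Hence $\lambda^{-1}\in\Zl$. Conversely, let $f$ be mobile, and choose $q\in p^\Z$ such that $\phi(f)^q$ lies in $K$ and has non-zero differential. For all but finitely many $\zeta\in\mu$, the function $\phi(f-\zeta)^q$ has a simple zero $D$. Then $\lambda/q=\tau_D(f-\zeta)\in\Zl$. Thus $\lambda\in\Zl^\times$.

For $f\in L^\times$, let $\nu(f)\in\widehat K$ be the class of $f$ minus $\lambda$ times the class of $\phi(f)$. We have to show that $\nu=0$. All $\tau_D$ kill $\nu(f)$, so by the purity of the branch locus, $\nu(f)$ is a character of $\pi_1(X_0)$. Let $C$ be a smooth hyperplane section. Its preimage in a connected \'etale cover is ample, hence connected. So $\pi_1(C)\to\pi_1(X_0)$ is onto, and $\nu(f)=0$ as soon as $Z_C$ kills $\nu(f)$.

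For every $D$, the valuation $v_D\circ\phi$ has rank one, and $\tau_D$ factors through it. By Fact~\ref{alt},~a),
\[
w_D=v_D\circ\phi. \leqno{(\dag)}
\]
So for $f\in U^1_{w_C}$, the group $Z_C$ kills both $f$ and $\phi(f)$, and $\nu(f)=0$. For two distinct smooth sections $C,C'$, Fact~\ref{alt},~e) gives $U^1_{w_C}U^1_{w_{C'}}=L^\times$. Hence $\nu=0$, that is, $\Phi=\lambda\cdot\Phi_\phi$. For the original field $L$, this proves 1) with $w=w_0$.

To 2): Let $(w,\phi',\epsilon)$ be as in 1), for the original field $L$. Then $Z_w=\Pi$, so $w\leq w_0<w_D$. The character $\tau_D$ factors through the composition of $w$ with $v_D\circ\phi'$, so this composition refines $w_D$. Since $v_D\circ\phi'$ has rank one, $w=w_0$.

Now let $f\in Lw_0$ be mobile, and set $t:=\phi(f)$, $t':=\phi'(f)$. Then $\psi f=\epsilon[t']$ and $\psi(1-f)=\epsilon[1-t']$. So $\kb(t)\ii=F^0_f\subseteq\kb(t')\ii$, and by $(*)$ these fields are equal. Both $t$ and $t'$ take the values $0,1,\infty$ at the same three places. So $t'=t^q$ for some $q\in p^\Z$, and $q=\lambda/\epsilon$ does not depend on $f$. Hence $\phi'$ is a Frobenius twist of $\phi$. \qed

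\section{Proof of Theorems~\ref{appl1} and~\ref{appl2}}

\subsec{A}{Fields of finite transcendence degree}

In Theorem~\ref{appl1}, the implications iii) $\Rightarrow$ ii) $\Rightarrow$ i) are clear. Assume i), and keep the notation of Section~2. Let $M:=\phi(Lw)\subseteq K\ii$ be given by Theorem~\ref{main}. We show that $M\ii=K\ii$. Let $\Omega$ be an algebraic closure of $K$. The fixed field of ${\rm Aut}(\Omega|M)$ is $M\ii$. So it suffices to show that each $\sigma\in{\rm Aut}(\Omega|M)$ fixes each $x\in K\setminus k$.

For $\zeta\in\mu$, choose a zero of $x-\zeta$ on $X_0$, and prolong its valuation to a valuation $v$ of $\Omega$. Let $v'$ be the restriction of $v\circ\sigma$ to $K$. Since $\Omega|\sigma K$ is algebraic, $v'$ has rank one and is trivial on the prime field $k_0$, and $\td(Kv'|k_0)=\td(K|k_0)-1$. These numbers are finite. So either $v'$ is a prime divisor of $K|k$, or it is non-trivial on $k$ and $\td(Kv'|kv')=2$. In both cases $Kv'|kv'$ is finitely generated and transcendental, hence $Z_{v'}\neq0$.

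The valuations $v$ and $v'$ agree on $M$. By $(\dag)$ and Proposition~\ref{local},~1), an element of $\Pi_K$ lies in $Z_v$ as soon as it kills the principal units of $v$ in $M$. Hence $Z_{v'}\subseteq Z_v$. By Fact~\ref{alt},~e), $v'$ and $v$ are equivalent on $K$. Since $\zeta\in M$, it follows that $v(\sigma x-\zeta)>0$, and so $v(\sigma x-x)>0$.

As $\zeta$ varies, this happens above infinitely many prime divisors of $X_0$. But every element of $\Omega$ is integral above all but finitely many of them. So $\sigma x-x$ has no inverse, and $\sigma x=x$. \qed

\begin{remark}\label{proper}
Without the finiteness hypothesis one can have $M\ii\neq K\ii$. Let $k$ be countable and algebraically closed, of infinite transcendence degree, and let $K=k(x,y)$. We build $M\subset K$ as an increasing union of finitely generated fields $M_j$ over which $x$ is transcendental. Each of the following steps preserves that property:
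\begin{itemize}[leftmargin=25pt]
\item[a)] Adjoin an element of $K$ which is algebraic over $M_j$.
\item[b)] For $h\in K^\times$, adjoin $hu^\ell$, where $u\in k$ is transcendental over $M_j(x,h)$.
\item[c)] Take a Severi--Brauer variety over $M_j$ which is split by $K$. It is split by a finitely generated field $M'$ with $M_j(x)\subseteq M'\subset K$. Adjoin the coordinates of a $K$-point which is generic over $M'$.
\end{itemize}
There are countably many tasks, so we can carry out all of them. Then $\mu\subset M$, and ${\rm H}^r(M,\Z/\ell)\to{\rm H}^r(K,\Z/\ell)$ is bijective for $r=1$ and injective for $r=2$. Hence $G_K(\ell)\to G_M(\ell)$ is an isomorphism, although $x\notin M\ii$.
\end{remark}

\subsec{B}{Bogomolov's program over arbitrary base fields}

Let $L$ be as in Theorem~\ref{appl2}, and let $(w,\phi,\epsilon)$ be attached to $\Phi$ by Theorem~\ref{main}. Let $u$ be a prime divisor of $L$ over its base field. The group $Z_u=Z_u\cap Z_w$ does not consist of pairwise alternating elements. So $u$ and $w$ are comparable, by Fact~\ref{alt},~e). Since $T_w=0\neq T_u$, the valuation $w$ is trivial. Thus $\phi$ extends to an embedding $L\ii\to K\ii$.

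By Lemma~\ref{roots}, $L$ satisfies the Hypothesis too. So $\Phi^{-1}$ gives in the same way an embedding $\phi':K\ii\to L\ii$. The composition $\phi\circ\phi'$ acts on $\Pi_K$ by an $\ell$-adic unit. By Theorem~\ref{main},~2), applied to the identity of $\Pc K$, it is a power of Frobenius. Hence $\phi:L\ii\to K\ii$ is an isomorphism, and the map in Theorem~\ref{appl2} is surjective. It is injective by Theorem~\ref{main},~2). \qed

\begin{thebibliography}{BRT}

\bibitem[Bo]{Bo} F.~A.~Bogomolov, {\it On two conjectures in birational algebraic geometry}, in: Algebraic Geometry and Analytic Geometry (Tokyo, 1990), Springer, 1991, 26--52.

\bibitem[BPS]{BPS} F.~A.~Bogomolov, A.~Pirutka and A.~M.~Silberstein, {\it Families of disjoint divisors on varieties}, Eur. J. Math. {\bf 2} (2016); arXiv:1504.05534.

\bibitem[BRT]{BRT} F.~A.~Bogomolov, M.~Rovinsky and Yu.~Tschinkel, {\it Homomorphisms of multiplicative groups of fields preserving algebraic dependence}, arXiv:1709.00639.

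\bibitem[BT1]{BT1} F.~A.~Bogomolov and Yu.~Tschinkel, {\it Reconstruction of function fields}, Geom. Funct. Anal. {\bf 18} (2008), 400--462.

\bibitem[BT2]{BT2} F.~A.~Bogomolov and Yu.~Tschinkel, {\it Reconstruction of higher-dimensional function fields}, Moscow Math. J. {\bf 11} (2011), 185--204.

\bibitem[BT3]{BT3} F.~A.~Bogomolov and Yu.~Tschinkel, {\it Milnor $K_2$ and field homomorphisms}, Surveys in Differential Geometry XIII, International Press, 2009, 223--244.

\bibitem[Ef]{Ef} I.~Efrat, {\it A Galois-theoretic characterization of $p$-adically closed fields}, Israel J. Math. {\bf 91} (1995), 273--284.

\bibitem[EP]{EP} A.~J.~Engler and A.~Prestel, {\it Valued Fields}, Springer, 2005.

\bibitem[Jo]{Jo} J.-P.~Jouanolou, {\it Th\'eor\`emes de Bertini et applications}, Progr. Math. {\bf 42}, Birkh\"auser, 1983.

\bibitem[Ko]{Ko} J.~Koenigsmann, {\it From $p$-rigid elements to valuations (with a Galois-characterization of $p$-adic fields)}, J. reine angew. Math. {\bf 465} (1995), 165--182.

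\bibitem[MS]{MS} A.~S.~Merkurjev and A.~A.~Suslin, {\it $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 1011--1046.

\bibitem[O1]{O1} OpenAI, {\it The Bogomolov--Pop reconstruction theorem}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem[O2]{O2} OpenAI, {\it Reconstruction of function fields from mod-$\ell$ Milnor K-theory}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem[P1]{P1} F.~Pop, {\it On the birational anabelian program initiated by Bogomolov I}, Invent. Math. {\bf 187} (2012), 511--533.

\bibitem[P2]{P2} F.~Pop, {\it Inertia elements versus Frobenius elements}, Math. Ann. {\bf 348} (2010), 1005--1017.

\bibitem[P3]{P3} F.~Pop, {\it Reconstruction of function fields from their pro-$\ell$ abelian divisorial inertia}, with an appendix by P.~Jossen, arXiv:1810.04768.

\bibitem[Ri]{Ri} P.~Ribenboim, {\it Le th\'eor\`eme d'approximation pour les valuations de Krull}, Math. Z. {\bf 68} (1957), 1--18.

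\bibitem[To1]{To1} A.~Topaz, {\it Commuting-liftable subgroups of Galois groups II}, J. reine angew. Math. {\bf 730} (2017); arXiv:1208.0583.

\bibitem[To2]{To2} A.~Topaz, {\it Recovering function fields from their integral $\ell$-adic cohomology with the Galois action}, arXiv:1910.03563. Its Section~2 reviews the local theory of [To1] and earlier work.

\end{thebibliography}

\end{document}
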